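\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sN}{\mathsf N}
\newcommand{\bN}{\vec{\mathsf N}}
\newcommand{\bx}{\mathbf x}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\sin@}{}
\newcommand{\sgin}{\sigma_{\rm in}}
\newcommand{\sgout}{\sigma_{\rm out}}

\begin{document}
\title{A note on measurement decoherence and large deviations\\ in interacting quantum gases}
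\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract.}
In a classical gas at equilibrium, an atypical density in a large subregion has
an exponentially small probability, and the exponent is given by the free energy.
For Bose and Fermi gases in the continuum, this was proved by Lebowitz, Lenci and
Spohn in the absence of interaction, and by Gallavotti, Lebowitz and Mastropietro
at low density. We prove it for superstable pair interactions with power-law decay,
in every dimension, at every temperature and chemical potential, and uniformly in
the container. Hard cores, attractive tails and phase transitions are allowed. We
also obtain the large deviation principle for the density profile. The proof can be phrased
using the description of measurement decoherence as an average along a modular
group. We move this average from the Gibbs state to its Hamiltonian, and show
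that the local conservation of particles makes the cost a surface term.}

\tableofcontents

\section{Introduction}

Einstein's fluctuation formula is one of the oldest links between probability and
thermodynamics. Applied to a gas at inverse temperature $\beta$ and chemical
potential $\mu$, it predicts that a large region $\Lambda$ inside a much larger
container holds $\rho|\Lambda|$ particles with probability
\begin{equation}
\exp\big(-\beta|\Lambda|\,[f(\rho)-\mu\rho+p(\mu)]+o(|\Lambda|)\big),
\label{einstein}
\end{equation}
where $f$ is the free energy density and $p$ the pressure. For classical gases
this is a theorem at all temperatures and densities; see~\cite{La,Ge}.

The mathematical study of~\eqref{einstein} for quantum gases began with
Lebowitz, Lenci and Spohn~\cite{LLS}, who treated ideal gases. Gallavotti,
Lebowitz and Mastropietro~\cite{GLM} proved it for interacting Bose and Fermi
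gases when both the typical and the observed density are small.\footnote{They also
treat Boltzmann statistics with a bounded repulsive potential, and weakly
interacting fermions on a lattice or on the line.} They pointed out the contrast
with the classical case, where no such restriction is needed. As far as we know,
the problem of removing it has remained open. The difficulty is that the number of
particles in $\Lambda$ does not commute with the Hamiltonian. Its generating
function is therefore not a ratio of partition functions, and the
Golden--Thompson inequality bounds it from the wrong side.

Later work has mostly concerned lattice systems: at high
temperature~\cite{NR,LR}, in one dimension~\cite{Og}, and in perturbative low
temperature regimes~\cite{DMNS}. Ogata and Rey-Bellet~\cite{OR} obtained the
analogue of~\eqref{einstein} for conserved quantities, assuming that the
restriction of the state to $\Lambda$ is comparable to the Gibbs state of
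$\Lambda$ up to factors $\e^{o(|\Lambda|)}$. Pettinari~\cite{Pe} and
Wesle~\cite{We} have recently shown that this weak Gibbs property can fail, even
for finite range interactions.

In this work we prove~\eqref{einstein} for interacting Bose and Fermi gases with
no restriction on temperature or chemical potential. Our argument has a formal parallel in the
work of Benoist, Bruneau, Jak\v si\'c, Panati and Pillet~\cite{BBJPP} on two-times
measurement entropy production. They represent the decoherence caused by a
measurement as an average along the modular group attached to the measured
observable. From this they deduce that the resulting statistics retain almost no
memory of the initial state. When the measured observable is a particle number,
the modular group consists of local gauge transformations, and it changes the
Hamiltonian only near the boundary of $\Lambda$. We show that, as a consequence,
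the counting statistics forget at volume order both the quantum coherence across
this boundary and everything that lies beyond it.

Section~\ref{sec-gas} describes the model and recalls its thermodynamics.
Section~\ref{sec-finite} explains the role of modular averaging for matrices.
The results are in Section~\ref{sec-main}, comments on them in
Section~\ref{sec-remarks}, and all proofs in Section~\ref{sec-proofs}.

\subsection{Continuous quantum gases}
\label{sec-gas}

We fix the dimension $d\ge1$, the inverse temperature $\beta>0$, and either Bose
or Fermi statistics. The pair potential is an even Borel function
$v:\rr^d\to(-\infty,+\infty]$. The set $\{v=+\infty\}$ is either empty or a closed
ball centered at the origin, possibly of radius zero, and $v$ is locally bounded
on its complement. A configuration $\bx=(x_1,\dots,x_N)$ has potential energy
$U(\bx)=\sum_{i<j}v(x_i-x_j)$. For $z\in\zz^d$, let $n_z(\bx)$ be the number of
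its points in the cell $Q_z=z+[0,1)^d$. Two assumptions are made throughout.

\begin{quote}{\bf (SS)} There are $A>0$ and $B\ge0$ such that
$U\ge\sum_z(An_z^2-Bn_z)$.
\end{quote}
\begin{quote}{\bf (Dec)} There are $\gamma,r_0,C>0$ such that
$|v(x)|\le C|x|^{-d-\gamma}$ for $|x|\ge r_0$.
\end{quote}
The first is Ruelle's superstability~\cite{Ru70}. Both hold for the Lennard-Jones
potential in $d=3$. Given (Dec), superstability also holds for hard spheres with
a bounded tail, and for any $v\ge0$ that is bounded away from zero near the origin.

A \emph{container} is a bounded open set $V\subset\rr^d$. Its $N$-particle space
consists of the symmetric, respectively antisymmetric, functions in $L^2(O_{V,N})$,
where $O_{V,N}=\{\bx\in V^N\mid U(\bx)<\infty\}$. The Hamiltonian $H_{V,N}$ is the
Friedrichs extension of $-\Delta+U$ from the smooth compactly supported functions
in this space. Summing over $N\ge0$ gives the Fock space $\cF_V$ and the
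Hamiltonian $H_V$. For a bounded Borel function $u$ on $\rr^d$, we write $\sN(u)$
for multiplication by $\sum_iu(x_i)$, and we set $\sN_\Lambda=\sN(1_\Lambda)$.
The partition function and the Gibbs state with local chemical potential $u$ are
\[
\Xi(V,u)=\tr\,\e^{-\beta(H_V-\sN(u))},\qquad
\omega_{V,u}=\Xi(V,u)^{-1}\e^{-\beta(H_V-\sN(u))}.
\]
The trace is finite by (SS) and comparison with an ideal gas. We identify states
with density matrices.

A state $\sigma$ on $\cF_V$ is \emph{admissible} if it commutes with the total
particle number and $\sigma(H_V)<\infty$ in the sense of quadratic forms. Its
entropy $S(\sigma)$ and the moments $\sigma(n_z^2)$ are then finite, and we set
\[
F_u(\sigma)=\sigma(H_V-\sN(u))-\beta^{-1}S(\sigma).
\]
An admissible state in a smaller container is admissible in $V$, with the same
value of $F_u$. The Gibbs variational principle reads
\begin{equation}
F_u(\sigma)\ge F_u(\omega_{V,u})=-\beta^{-1}\log\Xi(V,u).
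\label{gibbs}
\end{equation}

We use the classical theorem of Ruelle and Fisher on the thermodynamic limit;
see~\cite{Fi} and~\cite[Section~3.5]{Ru69}. Let $\Lambda_L=(0,L)^d$ and
$Z(L,N)=\tr\,\e^{-\beta H_{\Lambda_L,N}}$.

\begin{theorem}\label{thm-thermo}
There are a close packing density $\rho_c\in(0,\infty]$ and a continuous convex
function $f$ on $[0,\rho_c)$, with $f(0)=0$, such that:
\begin{enumerate}[{\rm(1)}]
\item If $L\to\infty$ and $N/L^d\to\rho\in[0,\rho_c)$, then
$-(\beta L^d)^{-1}\log Z(L,N)\to f(\rho)$.
\item For every $\mu\in\rr$,
\[
p(\mu)=\lim_{L\to\infty}\frac{\log\Xi(\Lambda_L,\mu)}{\beta L^d}
=\sup_{0\le\rho<\rho_c}\big(\mu\rho-f(\rho)\big)<\infty.
\]
\end{enumerate}
\end{theorem}

It is (SS) that makes $p$ finite for all $\mu$. If $\rho_c<\infty$, we define
$f(\rho_c)$ as the left limit. We set $f=+\infty$ outside $[0,\rho_c]$. Then $f$
and $p$ are Legendre transforms of each other.

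\subsection{Measurement decoherence in finite quantum systems}
\label{sec-finite}

Let $X$ be a Hermitian matrix with spectral projections $P_a$, and let
\[
\varsigma^\theta(Y)=\e^{\ii\theta X}Y\e^{-\ii\theta X}
\]
be the modular group of the state proportional to $\e^X$. A measurement of $X$
replaces a state $\nu$ by
\begin{equation}
\bar\nu=\sum_aP_a\nu P_a=\lim_{R\to\infty}\frac1R\int_0^R\varsigma^\theta(\nu)\,\dd\theta,
\label{average}
\end{equation}
and the law of the outcome depends only on $\bar\nu$. In~\cite{BBJPP} the last
expression is used to define and analyze measurement statistics in infinite
systems. Our bounds can likewise be
expressed through the modular orbit of the initial state.

Suppose that $\nu$ is proportional to $\e^{-\beta K}$. Every point of its orbit is
then a Gibbs state, with Hamiltonian $\varsigma^\theta(K)$. Their average is not
in general a Gibbs state of a tractable Hamiltonian, so we move the average out of
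the state, in two ways. First, let $\bar K$ be the average~\eqref{average} of $K$.
Peierls' inequality gives
\begin{equation}
\tr(P_a\e^{-\beta K})\ge\tr(P_a\e^{-\beta\bar K}).
\label{lower}
\end{equation}
Second, an upper bound comes from averaging along the imaginary direction:
\begin{equation}
\log\tr(\e^X\e^{-\beta K})\le\int_{-1/2}^{1/2}
\log\tr\exp\big(X-\beta\re\varsigma^{\ii\theta}(K)\big)\,\dd\theta.
\label{upper}
\end{equation}
Here $\re Y=(Y+Y^*)/2$. Lemmas~\ref{lem-lower} and~\ref{lem-upper} are the
versions of these inequalities for the gas, and their proofs apply to matrices
as well.

Both bounds involve only partition functions. They are useful when the orbit of
$K$ stays close to $K$. For the gas and $X=\beta\sN(\phi)$, the orbit consists of
Hamiltonians with a vector potential proportional to $\nabla\phi$. If $\phi$ is a
multiple of a smoothed indicator function of $\Lambda$, this is a boundary
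perturbation.

\subsection{Main results}
\label{sec-main}

Fix an integer $k\ge1$, a chemical potential $\mu\in\rr$, and $M\ge|\mu|$. For
$L\ge3$, an \emph{$L$-setting} consists of a container $V$, pairwise disjoint
translates $\Lambda_1,\dots,\Lambda_k\subset V$ of $(0,L)^d$, and a Borel function
$u$ with $|u|\le M$ that equals $\mu$ on these cubes. Nothing is assumed about
the size or shape of $V$, or about the values of $u$ elsewhere. We write
\[
\bN=(\sN_{\Lambda_1},\dots,\sN_{\Lambda_k}),\qquad
u_\lambda=u+\sum_{j=1}^k\lambda_j1_{\Lambda_j}\quad(\lambda\in\rr^k),
\]
and denote by $\PP$ the law of the particle positions in the state $\omega_{V,u}$.

The first result says that the failure of $\bN$ to commute with the Hamiltonian
has an effect of surface order.

\begin{theorem}\label{thm-surface}
For every $\lambda\in\rr^k$ there is a constant $C$ such that, for all $L\ge3$
and all $L$-settings,
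\[
0\le\log\omega_{V,u}\big(\e^{\beta\lambda\cdot\bN}\big)
-\log\frac{\Xi(V,u_\lambda)}{\Xi(V,u)}\le CL^{d-1}.
\]
\end{theorem}

Our main result is the fluctuation formula, with the rate function
\[
I(\rho)=\beta\big(f(\rho)-\mu\rho+p(\mu)\big).
\]

\begin{theorem}\label{thm-main}
The following hold as $L\to\infty$. The limits in {\rm(1)} and {\rm(2)} are
uniform over all $L$-settings.
\begin{enumerate}[{\rm(1)}]
\item For every $\lambda\in\rr^k$,
\[
\frac1{\beta L^d}\log\omega_{V,u}\big(\e^{\beta\lambda\cdot\bN}\big)
\to\sum_{j=1}^k\big(p(\mu+\lambda_j)-p(\mu)\big).
\]
\item If $N_j=N_j(L)$ are non-negative integers with
$N_j/L^d\to\rho_j\in[0,\rho_c)$, then
\[
\frac1{L^d}\log\PP\big(\sN_{\Lambda_1}=N_1,\dots,\sN_{\Lambda_k}=N_k\big)
\to-\sum_{j=1}^kI(\rho_j).
\]
\item Along any family of $L$-settings, $\bN/L^d$ satisfies the large deviation
principle with speed $L^d$ and good rate function $\sum_jI(\rho_j)$.
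\end{enumerate}
\end{theorem}

For $k=1$ and $u\equiv\mu$, Part~(2) is~\eqref{einstein}. Since $k$ is arbitrary,
one can also resolve the density in space. Take $k=1$ and $\Lambda_1=(0,L)^d$,
and consider the random measure on $[0,1]^d$ given by
\[
\xi_L=L^{-d}\sum_{x_i\in\Lambda_1}\delta_{x_i/L}.
\]

\begin{theorem}\label{thm-profile}
Along any family of such $L$-settings, $\xi_L$ satisfies the large deviation
principle in the weak topology, with speed $L^d$ and good rate function
\[
\cI(\xi)=\begin{cases}\int_{[0,1]^d}I(\rho(y))\,\dd y&\text{if }\dd\xi=\rho(y)\,\dd y,\\
+\infty&\text{if $\xi$ is not absolutely continuous.}\end{cases}
\]
\end{theorem}

Finally, the container may be sent to infinity before $L$.

\begin{theorem}\label{thm-infinite}
For fixed cubes, the laws of $\bN$ in the states $\omega_{V,\mu}$ form a tight
family. For each $L$, choose the cubes and any weak limit point of these laws as
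$V\uparrow\rr^d$. Then all conclusions of Theorem~\ref{thm-main} hold for the
chosen limit points.
\end{theorem}

\subsection{Remarks}
\label{sec-remarks}

\noindent{\bf 1. Phase transitions.} We do not assume that $p$ is differentiable,
or that the equilibrium state is unique. At a first order transition $I$ vanishes
on the coexistence interval, and Theorem~\ref{thm-main}(2) holds inside this
interval too. Bose--Einstein condensation is not excluded either. The case
$N_1=0$ shows that a cube is empty with probability
$\exp(-\beta p(\mu)L^d+o(L^d))$.

\medskip
\noindent{\bf 2. Two mechanisms of stability.} In~\cite{BBJPP}, the statistics
do not depend on the initial state because the modular group is ergodic. Here
they do not depend, at volume order, on the container or on the exterior values
of $u$, which may select different phases. The gauge group is far from ergodic.
What we use instead is that its orbit through the Hamiltonian moves only boundary
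terms. In particular, we never compare the reduced density matrix of $\Lambda$
with a local Gibbs state, so the examples of~\cite{Pe,We} are no obstacle.

\medskip
\noindent{\bf 3. Origin of the tools.} The computation of
$\re\varsigma^{\ii\theta}(K)$ is the exponential conjugation used by
Davies~\cite{Da} for heat kernel bounds. The passage from the real part of a
generator to a trace estimate is a time-dependent form of the matrix inequalities
of Bernstein and Cohen~\cite{Be,Co}. Localization in Fock space is taken from
Derezi\'nski and G\'erard~\cite{DG}, and its combination with entropy inequalities
from Hainzl, Lewin and Solovej~\cite{HLS}. Proposition~\ref{prop-moments} is a
weak quantum analogue of Ruelle's superstability estimates~\cite{Ru70}; for
bounds of this kind obtained by path integrals, see~\cite{Pa}. The use of corridors
in Section~\ref{sec-proof-main} follows~\cite{Fi}.

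\medskip
\noindent{\bf 4. What is not covered.} Assumption (Dec) excludes Coulomb forces.
Assumption (SS) excludes the ideal gases of~\cite{LLS} and other interactions that
are merely stable. We do not determine the surface order correction
to~\eqref{einstein}, and we do not treat fluctuations of the energy.

\section{Proofs}
\label{sec-proofs}

Below, $C$ denotes constants that depend only on $d$, $\beta$, $v$ and the fixed
parameters of the statement at hand. They never depend on $L$, on $V$, on the
position of the cubes, or on $u$ beyond its sup norm. The same applies to the
terms $o(L^d)$.

We begin with the two averaging inequalities. The first is the variational form
of~\eqref{lower}: a state supported in one sector sees only the corresponding
block of the decohered Hamiltonian.

\begin{lemma}\label{lem-lower}
Let $\Pi$ be a joint spectral projection of $\bN$, and let $\sigma$ be an
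admissible state with $\sigma(\Pi)=1$. Then
\[
\log\omega_{V,u}(\Pi)\ge-\beta F_u(\sigma)-\log\Xi(V,u).
\]
\end{lemma}

\begin{proof}
Let $K=H_V-\sN(u)$. Write $\sigma=\sum_ic_i|\psi_i\rangle\langle\psi_i|$ with
$c_i>0$ and orthonormal $\psi_i$. These vectors lie in the range of $\Pi$ and in
the form domain of $K$. Two applications of Jensen's inequality give
\[
\tr(\Pi\e^{-\beta K})\ge\sum_i\e^{-\beta\langle\psi_i,K\psi_i\rangle}
\ge\exp\sum_ic_i\big(-\beta\langle\psi_i,K\psi_i\rangle-\log c_i\big)
=\e^{-\beta F_u(\sigma)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem-upper}
Let $\phi$ be a smooth, compactly supported real function on $\rr^d$. Then
\[
\log\tr\big(\e^{\beta\sN(\phi)}\e^{-\beta(H_V-\sN(u))}\big)
\le\int_{-1/2}^{1/2}\log\Xi\big(V,u+\phi+\beta^2\theta^2|\nabla\phi|^2\big)\,\dd\theta.
\]
\end{lemma}

\begin{proof}
We first work in a non-trivial sector with a fixed number of particles. There,
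$X=\beta\sN(\phi)$ is bounded, $K=H_V-\sN(u)$ has compact resolvent, and
$\e^{\theta X}$ preserves the form domain of $K$. For $\psi$ in this domain and
$\theta\in\rr$,
\[
\re\langle\nabla\e^{\theta X}\psi,\nabla\e^{-\theta X}\psi\rangle
=\|\nabla\psi\|^2-\beta^2\theta^2\langle\psi,\sN(|\nabla\phi|^2)\psi\rangle.
\]
The potential terms commute with $X$. Hence the operator
$Y(\theta)=X-\beta\e^{\theta X}K\e^{-\theta X}$ satisfies, on its domain,
\begin{equation}
\re\langle\psi,Y(\theta)\psi\rangle=-\beta\langle\psi,K(\theta)\psi\rangle,\qquad
K(\theta)=H_V-\sN\big(u+\phi+\beta^2\theta^2|\nabla\phi|^2\big),
\label{realpart}
\end{equation}
where the right-hand side is a quadratic form. Let
$\epsilon_1(\theta)\le\epsilon_2(\theta)\le\cdots$ be the eigenvalues of
$K(\theta)$. They are continuous and even in $\theta$.

For $\theta\ge0$ set $G(\theta)=\e^{\theta X}\e^{-\theta\beta K}$. This family is
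strongly continuous, each $G(\theta)$ is injective, and
$G'(\theta)=Y(\theta)G(\theta)$ for $\theta>0$. Let $s_1\ge s_2\ge\cdots$ be the
singular values of $G(1/2)$, so that $\sum_is_i^2=\tr(\e^X\e^{-\beta K})$.
Choose orthonormal eigenvectors $\psi_1,\dots,\psi_l$ of $G(1/2)^*G(1/2)$ for the
eigenvalues $s_1^2,\dots,s_l^2$. Let $\Gamma(\theta)>0$ be the Gram determinant of
$G(\theta)\psi_1,\dots,G(\theta)\psi_l$. Then $\Gamma(0)=1$ and
$\Gamma(1/2)=\prod_{i\le l}s_i^2$.

For $\theta>0$, let $e_1,\dots,e_l$ be an orthonormal basis of the span of the
vectors $G(\theta)\psi_i$. Liouville's formula, \eqref{realpart} and the min-max
principle give
\[
\frac{\dd}{\dd\theta}\log\Gamma(\theta)
=2\re\sum_{i\le l}\langle e_i,Y(\theta)e_i\rangle
\le-2\beta\sum_{i\le l}\epsilon_i(\theta).
\]
Integrating over $(0,1/2)$, we obtain for every $l$
\[
\prod_{i\le l}s_i^2\le\prod_{i\le l}\e^{-\beta\bar\epsilon_i},\qquad
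\bar\epsilon_i=\int_{-1/2}^{1/2}\epsilon_i(\theta)\,\dd\theta.
\]
For non-increasing positive sequences, domination of all partial products implies
domination of the sums~\cite[Chapter~1]{Si}. Thus
$\tr(\e^X\e^{-\beta K})\le\sum_i\e^{-\beta\bar\epsilon_i}$.

We now sum over the particle number, letting $i$ run over the eigenvalues of all
sectors. By H\"older's inequality,
\[
\log\sum_i\e^{-\beta\bar\epsilon_i}
\le\int_{-1/2}^{1/2}\log\sum_i\e^{-\beta\epsilon_i(\theta)}\,\dd\theta,
\]
which is the claim.
\end{proof}

To control boundary terms uniformly in $V$ we need some notation. By (SS),
$v\ge-2B$. Together with (Dec), this provides a summable function
$g(w)=C(1+|w|)^{-d-\gamma}$ on $\zz^d$ such that, for $x\in Q_z$ and $y\in Q_{z+w}$,
\begin{equation}
v(x-y)\ge-g(w),\qquad\text{and}\qquad v(x-y)\le g(w)\ \text{ if }\ |x-y|\ge r_0.
\label{gbound}
\end{equation}
By dominated convergence,
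\[
\varepsilon(L)=\sum_{w\in\zz^d}g(w)\min\Big(1,\frac{|w|+1}L\Big)\to0
\qquad(L\to\infty).
\]

For an open cube $\Lambda$ of side $L\ge3$, let $\Lambda^\pm$ be the concentric
open cubes of sides $L\pm2$. We fix smooth functions $\chi^\pm$, with gradients
bounded by a constant depending only on $d$, such that
\[
1_{\Lambda^-}\le\chi^-\le1_\Lambda\le\chi^+\le1_{\Lambda^+}.
\]
We also require that $\chi^+=1$ near $\bar\Lambda$, and that $\chi^+$ has compact
support in $\Lambda^+$. For $w\in\zz^d$ let
\[
D(\Lambda,w)=\{z\in\zz^d\mid Q_z\cap\Lambda^+\ne\emptyset,\ Q_{z+w}\not\subset\Lambda\}.
\]
Every point of this set lies within distance $|w|+C$ of $\partial\Lambda$, and so
\begin{equation}
|D(\Lambda,w)|\le CL^d\min\Big(1,\frac{|w|+1}L\Big).
\label{count}
\end{equation}

\begin{lemma}\label{lem-cut}
Let $\sigma$ be an admissible state in $V$, and set $a_z=\sigma(n_z^2)$. Let
$\Lambda$ be an open cube of side $L\ge3$, not necessarily contained in $V$. There
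are admissible states $\sgin$ in $V\cap\Lambda^+$ and $\sgout$ in
$V\setminus\bar\Lambda$ such that:
\begin{enumerate}[{\rm(1)}]
\item $\sgin(n_z^2)\le a_z$ and $\sgout(n_z^2)\le a_z$ for all $z$. Moreover,
$\sgin(n_z^2)=a_z$ if $Q_z\subset\Lambda$.
\item For every bounded $u$, we have
$F_u(\sgin)+F_u(\sgout)\le F_u(\sigma)+\cE(\Lambda)$, where
\[
\cE(\Lambda)=C\sum_{w\in\zz^d}g(w)\sum_{z\in D(\Lambda,w)}(a_z+a_{z+w}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Set $j_1=\sin(\pi\chi^+/2)$ and $j_2=\cos(\pi\chi^+/2)$. Define
$J:\cF_V\to\cF_{V\cap\Lambda^+}\otimes\cF_{V\setminus\bar\Lambda}$ as follows.
For an $N$-particle vector $\psi$, the component of $J\psi$ with $l$ particles in
the first factor is
\[
(J\psi)(\bx';\bx'')=\binom Nl^{1/2}\prod_{i=1}^lj_1(x'_i)\prod_{i=1}^{N-l}j_2(x''_i)\,
\psi(\bx',\bx'').
\]
Since $j_1^2+j_2^2=1$ and $|\psi|^2$ is symmetric, $J$ is an isometry. Let $\sgin$
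and $\sgout$ be the partial traces of $J\sigma J^*$. Each commutes with its own
particle number.

The law of $(\bx',\bx'')$ in $J\sigma J^*$ is obtained by drawing $\bx$ from
$\sigma$, and then assigning each point $x$ independently to $\bx'$ with
probability $j_1(x)^2$, and otherwise to $\bx''$. This proves~(1). It also gives
$\sgin(\sN(u))+\sgout(\sN(u))=\sigma(\sN(u))$.

For smooth $\psi$ with compact support in $O_{V,N}$, the product rule gives the
IMS formula
\[
\|\nabla J\psi\|^2=\|\nabla\psi\|^2
+\big\langle\psi,\sN(|\nabla j_1|^2+|\nabla j_2|^2)\psi\big\rangle.
\]
The last operator is at most $C\sum_{z\in D(\Lambda,0)}n_z^2$. For the potential
energy, \eqref{gbound} gives
\begin{align*}
U(\bx')+U(\bx'')&\le U(\bx)+\sum_{z,w}g(w)\,n_z(\bx')\,n_{z+w}(\bx'')\\
&\le U(\bx)+\frac12\sum_wg(w)\sum_{z\in D(\Lambda,w)}\big(n_z(\bx)^2+n_{z+w}(\bx)^2\big).
\end{align*}
For fixed $N$ the error terms are bounded. Hence $J$ maps the form domain into the
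form domain of the sum of the two Hamiltonians, and the resulting energy
inequality extends to it by closure. The energies of $\sgin$ and $\sgout$
therefore add up to at most $\sigma(H_V)+\cE(\Lambda)$. In particular both states
are admissible. Finally, subadditivity of entropy gives
$S(\sigma)=S(J\sigma J^*)\le S(\sgin)+S(\sgout)$, and~(2) follows.
\end{proof}

\begin{proposition}\label{prop-moments}
For every $M>0$ there is $m<\infty$ such that $\omega_{V,u}(n_z^2)\le m$ for all
containers $V$, all $u$ with $|u|\le M$, and all $z\in\zz^d$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem-cut} to $\sigma=\omega_{V,u}$ and a cube $\Lambda$ of side
$3R$, where $R\ge1$ is an integer. By~\eqref{gibbs}, $F_u(\sigma)\le F_u(\sgout)$.
Hence $F_u(\sgin)\le\cE(\Lambda)$.

On configurations in $\Lambda^+$, (SS) gives
\[
U-\sN(u)\ge\frac A2\sum_zn_z^2+\sN(1)-CR^d.
\]
The ideal gas in $\Lambda^+$, with Dirichlet boundary conditions and chemical
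potential $-1$, has a partition function bounded by $\e^{CR^d}$ for either
statistics. Its variational principle yields
$F_u(\sgin)\ge\frac A2\sum_z\sgin(n_z^2)-CR^d$. By Lemma~\ref{lem-cut}(1),
\begin{equation}
\frac A2\sum_{z:\,Q_z\subset\Lambda}a_z\le CR^d+\cE(\Lambda).
\label{local}
\end{equation}

Call a set $y+\{0,\dots,R-1\}^d$, with $y\in\zz^d$, a block. Let $b$ be the
maximum over blocks of the sum of $a_z$ on the block. It is finite and attained,
because $V$ is bounded. Let $y$ define a maximizing block. For
$t\in\{1,\dots,R\}^d$, the cube $\Lambda(t)=y-t+(0,3R)^d$ contains all cells of
this block. For this cube the left-hand side of~\eqref{local} is at least $Ab/2$.

We average over $t$. A given $z$ lies within distance $|w|+C$ of
$\partial\Lambda(t)$ for at most a fraction $C\min(1,(|w|+1)/R)$ of the values
of~$t$. Moreover, all the sets $D(\Lambda(t),w)$ lie in a fixed union of $5^d$
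blocks. The sums of $a_z$ and of $a_{z+w}$ over this union are each at most
$5^db$. Consequently,
\[
\frac A2b\le CR^d+C\varepsilon(R)\,b.
\]
Choose $R$, independently of $V$ and $u$, so that $C\varepsilon(R)\le A/4$.
Then $a_z\le b\le4CR^d/A$ for all $z$.
\end{proof}

Since $n_z\le n_z^2$, a state with $\sup_z\sigma(n_z^2)\le m$ satisfies
\begin{equation}
\sigma\big(\sN_{\Lambda^+\setminus\Lambda^-}\big)\le CmL^{d-1}
\label{layer}
\end{equation}
for every cube $\Lambda$ of side $L\ge3$.

\subsection{Proof of Theorem~\ref{thm-surface}}

The lower bound is the Golden--Thompson inequality~\cite[Chapter~8]{Si}, applied
in each sector of fixed particle number.

For the upper bound, let $\chi_j$ be the function $\chi^+$ of $\Lambda_j$ if
$\lambda_j\ge0$, and its function $\chi^-$ otherwise. Set
\[
\phi=\sum_j\lambda_j\chi_j,\qquad\tilde u=u+\phi+\tfrac14\beta^2|\nabla\phi|^2.
\]
Then $\lambda\cdot\bN\le\sN(\phi)$, and both sides are multiplication operators.
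Lemma~\ref{lem-upper} and the monotonicity of $\Xi$ in its second argument give
\[
\omega_{V,u}\big(\e^{\beta\lambda\cdot\bN}\big)\le\frac{\Xi(V,\tilde u)}{\Xi(V,u)}.
\]
The function $\tilde u-u_\lambda$ is bounded by $C$ and vanishes outside
$\bigcup_j(\Lambda_j^+\setminus\Lambda_j^-)$. Let $\tilde\omega=\omega_{V,\tilde u}$.
By~\eqref{gibbs}, Proposition~\ref{prop-moments} and~\eqref{layer},
\[
\log\Xi(V,\tilde u)=-\beta F_{u_\lambda}(\tilde\omega)
+\beta\tilde\omega\big(\sN(\tilde u-u_\lambda)\big)
\le\log\Xi(V,u_\lambda)+CL^{d-1}.
\]
This completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm-main}}
\label{sec-proof-main}

Fix $\lambda\in\rr^k$ and integers $N_j$ with $N_j/L^d\to\rho_j\in[0,\rho_c)$.
Let $\Pi$ be the projection onto the sector $\bN=(N_1,\dots,N_k)$. We claim that,
for large $L$, there is an admissible state $\sigma$ in $V$ with $\sigma(\Pi)=1$ and
\begin{equation}
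\beta F_u(\sigma)\le-\log\Xi(V,u_\lambda)
+\beta L^d\sum_{j=1}^k\big(p(\mu+\lambda_j)+f(\rho_j)-\mu\rho_j\big)+o(L^d).
\label{surgery}
\end{equation}
We construct it by emptying the cubes and then refilling them.

\medskip
\noindent{\em Step 1: emptying.} Let $\sigma_0=\omega_{V,u_\lambda}$. For
$j=1,\dots,k$, apply Lemma~\ref{lem-cut} to $\sigma_{j-1}$ and $\Lambda_j$. Call
the outer state $\sigma_j$ and the inner state $\tau_j$. By
Proposition~\ref{prop-moments} and Lemma~\ref{lem-cut}(1), all these states have
second moments of $n_z$ bounded by a common constant $m$. By~\eqref{count}, each
error $\cE(\Lambda_j)$ is at most $CmL^d\varepsilon(L)=o(L^d)$.

The state $\tau_j$ lives in $\Lambda_j^+$, and $u_\lambda=\mu+\lambda_j$ on
$\Lambda_j$. By~\eqref{layer}, \eqref{gibbs} and Theorem~\ref{thm-thermo}(2),
\[
F_{u_\lambda}(\tau_j)\ge-\beta^{-1}\log\Xi(\Lambda_j^+,\mu+\lambda_j)-CL^{d-1}
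=-L^dp(\mu+\lambda_j)+o(L^d).
\]
The last state $\sigma_k$ lives in $V'=V\setminus\bigcup_j\bar\Lambda_j$, where
$u_\lambda=u$. Adding the $k$ inequalities of Lemma~\ref{lem-cut}(2) gives
\begin{equation}
F_u(\sigma_k)\le-\beta^{-1}\log\Xi(V,u_\lambda)+L^d\sum_jp(\mu+\lambda_j)+o(L^d).
\label{empty}
\end{equation}

\medskip
\noindent{\em Step 2: refilling.} Fix $0<\eta<\gamma/(d+\gamma)$ and set
$r=L^{1-\eta}$. Let $\Lambda_j^\circ$ be the open cube of side $L-2r$ concentric
with $\Lambda_j$, and let $\kappa_j$ be the canonical Gibbs state of $N_j$
particles in it. By Theorem~\ref{thm-thermo}(1), $\kappa_j$ exists for large $L$ and
\begin{equation}
F_u(\kappa_j)=-\beta^{-1}\log Z(L-2r,N_j)-\mu N_j
=L^d\big(f(\rho_j)-\mu\rho_j\big)+o(L^d).
\label{canonical}
\end{equation}

The sets $V',\Lambda_1^\circ,\dots,\Lambda_k^\circ$ are at mutual distances at
least $r$, and $r\ge r_0$ for large $L$. Symmetrization, or antisymmetrization,
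identifies the tensor product of their Fock spaces with the Fock space of their
union. Let $\sigma=\sigma_k\otimes\kappa_1\otimes\dots\otimes\kappa_k$. Then
$\sigma(\Pi)=1$. The entropy, the kinetic energy and $\sN(u)$ are additive over
the factors.

It remains to bound the interaction between different factors. Let
$N=\sum_jN_j=O(L^d)$. By (Dec), the interaction between different cubes is at most
\[
CN^2r^{-d-\gamma}=O\big(L^{d-\gamma+\eta(d+\gamma)}\big)=o(L^d).
\]
The particles in $V'$ are independent of those in the cubes, and
$\sigma_k(n_z)\le m$. By~\eqref{gbound}, their mean interaction with the cubes is
at most
\[
Nm\sum_{|w|\ge r-\sqrt d}g(w)=o(L^d).
\]
Thus $\sigma$ is admissible and
$F_u(\sigma)\le F_u(\sigma_k)+\sum_jF_u(\kappa_j)+o(L^d)$. Combining this
with~\eqref{empty} and~\eqref{canonical} proves~\eqref{surgery}.

\medskip
\noindent{\em Step 3: conclusion.} Taking $\lambda=0$ in~\eqref{surgery} and
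applying Lemma~\ref{lem-lower} gives
\begin{equation}
\log\omega_{V,u}(\Pi)\ge-L^d\sum_jI(\rho_j)+o(L^d).
\label{ldlower}
\end{equation}

For general $\lambda$, we combine~\eqref{surgery} with the bound
$\beta F_u(\sigma)\ge-\log\Xi(V,u)$ and with Theorem~\ref{thm-surface}. The result is
\[
\frac1{\beta L^d}\log\omega_{V,u}\big(\e^{\beta\lambda\cdot\bN}\big)
\le\sum_j\big(p(\mu+\lambda_j)+f(\rho_j)-\mu\rho_j\big)+o(1).
\]
The $\rho_j\in[0,\rho_c)$ are arbitrary, and the infimum of $f(\rho)-\mu\rho$ over
this interval is $-p(\mu)$. This proves the upper bound in Part~(1).

Next, we have the elementary inequality
\begin{equation}
\omega_{V,u}\big(\e^{\beta\lambda\cdot\bN}\big)
\ge\e^{\beta\sum_j\lambda_jN_j}\,\omega_{V,u}(\Pi).
\label{chebyshev}
\end{equation}
The functions $\lambda\mapsto\beta(p(\mu+\lambda)-p(\mu))$ and $I$ are dual under
the pairing $\beta\lambda\rho$. Inserting~\eqref{ldlower} in~\eqref{chebyshev} and
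optimizing over the $\rho_j$ gives the lower bound in Part~(1). Inserting
Part~(1) in~\eqref{chebyshev} and optimizing over $\lambda$ gives the upper bound
in Part~(2). Its lower bound is~\eqref{ldlower}.

For Part~(3), note that the limit in Part~(1) is finite for all $\lambda$. Hence
$I$ is a good rate function, and the upper bound for closed sets follows
from~\cite[Theorem~2.3.6(a)]{DZ}. The lower bound for open sets follows from
Part~(2), because every $\rho$ with $I(\rho)<\infty$ is a limit of points of
$[0,\rho_c)$ along which $I$ converges to $I(\rho)$.\qed

\subsection{Proof of Theorem~\ref{thm-profile}}

The function $I$ is non-negative, convex and lower semicontinuous. It grows
faster than linearly, because $p$ is finite everywhere. The densities in a level
set of $\cI$ therefore form a convex, closed and uniformly integrable subset of
$L^1$. Such a set is weakly compact, so $\cI$ is a good rate function.

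We metrize weak convergence by the bounded Lipschitz distance ${\rm dist}$.
Partition $[0,1]^d$ into $l^d$ equal cubes. For a finite measure $\xi$, let
$\xi^{(l)}$ be obtained by spreading the mass of each cube uniformly over it. Then
\[
{\rm dist}(\xi,\xi^{(l)})\le\sqrt d\,l^{-1}\xi([0,1]^d),\qquad
\cI(\xi^{(l)})\le\cI(\xi),
\]
the second bound by Jensen's inequality. Almost surely no particle lies on a face
of the partition. We apply Theorem~\ref{thm-main}(3) to the $l^d$ corresponding
cubes of side $L/l$. It shows that $\xi_L^{(l)}$ satisfies the large deviation
principle with speed $L^d$. The rate function equals $\cI$ on measures whose
density is constant on each cube, and $+\infty$ elsewhere. By
Theorem~\ref{thm-main}(1) and Chebyshev's inequality, for every $\delta>0$,
\begin{equation}
\lim_{l\to\infty}\limsup_{L\to\infty}L^{-d}\log
\PP\big({\rm dist}(\xi_L,\xi_L^{(l)})>\delta\big)=-\infty.
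\label{approx}
\end{equation}

Suppose that $\cI(\xi)<\infty$. For large $l$, the open ball of radius $\delta$
about $\xi$ contains $\xi^{(l)}$. Hence $\xi_L^{(l)}$ lies in this ball with
probability at least $\exp(-L^d\cI(\xi)+o(L^d))$. By~\eqref{approx}, the same
bound holds for $\xi_L$ and the ball of radius $2\delta$. This is the lower bound.

If $\mathcal C$ is a closed set and $\mathcal C^\delta$ is its closed
$\delta$-neighborhood, then~\eqref{approx} gives
\[
\limsup_{L\to\infty}L^{-d}\log\PP(\xi_L\in\mathcal C)\le-\inf_{\mathcal C^\delta}\cI.
\]
Since $\cI$ is good, the infimum tends to $\inf_{\mathcal C}\cI$ as
$\delta\downarrow0$. This is the upper bound.\qed

\subsection{Proof of Theorem~\ref{thm-infinite}}

Tightness follows from Proposition~\ref{prop-moments}. The vector $\bN$ has
integer values, so its point probabilities converge along any weakly convergent
sequence. Fix $\lambda$. For each large $L$, Theorem~\ref{thm-main}(1) at
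$2\lambda$ bounds the second moment of $\e^{\beta\lambda\cdot\bN}$ uniformly in
$V$. The generating function at $\lambda$ therefore converges as well.

The limits in Parts~(1) and~(2) of Theorem~\ref{thm-main} are uniform in $V$, so
they hold for the limit points. Part~(3) was deduced from these two parts
alone.\qed

\end{document}
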